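\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\bB}{\overline{B}}

\begin{document}
\title[Flat bundles of Kirchberg algebras]{Flat bundles of Kirchberg algebras and the homology of their automorphism groups}
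\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Mather--Thurston theorem for every Kirchberg algebra $A$: the map from the classifying space of flat $A$-bundles to the classifying space of all $A$-bundles is acyclic. Hence all cohomological invariants of group actions on $A$ are characteristic classes of bundles, with no hypothesis on the group or the action. The space $BGL_1(KU)$ of twists of $K$-theory is the plus construction of the classifying space of the abstract group $\Aut(\OO_\infty\otimes\K)$, and the groups $\Aut(\OO_2)$ and $\Aut(\OO_\infty)$ are acyclic. We also prove the corresponding theorem for unitary groups.
\end{abstract}

\tableofcontents

\section{Introduction}

Locally trivial bundles of $C^*$-algebras with fibre $A$ are glued from transition functions with values in $\Aut(A)$, which carries the point-norm topology. They are classified by maps to $B\Aut(A)$. A bundle with locally constant transition functions is called flat, and it amounts to an action of the fundamental group of the base on $A$. Flat bundles are classified by maps to $B\Aut(A)^\delta$, where $\delta$ indicates the discrete topology. The passage from group actions to bundles is therefore described by a single map
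\begin{equation}\label{eq:map}
B\Aut(A)^\delta\longrightarrow B\Aut(A).
\end{equation}

The target of \eqref{eq:map} is well understood when $A$ is a Kirchberg algebra, that is, separable, simple, nuclear and purely infinite. Dadarlat expressed its homotopy groups in terms of $KK$-theory \cite{Dad}. If $D$ is strongly self-absorbing, then $B\Aut(D\otimes\K)$ is an infinite loop space and represents the first group $E^1_D(X)$ of a cohomology theory \cite{DP1}, \cite{DP2}. Dadarlat, McClure and Pennig \cite{DMP} computed this group for all $D$ in the UCT class.

One of the motivations given in \cite{DMP} is Izumi's conjecture \cite{IM}, now a theorem of Meyer \cite{Mey} and Gabe and Szab\'o \cite{GS}. It says that outer actions of a countable torsion-free amenable group $\Gamma$ on a stable Kirchberg algebra are classified by their bundles over $B\Gamma$. Versions for cocycle actions and $\Gamma$-kernels are studied in \cite{Izu}, \cite{PT}. For arbitrary groups and actions the bundle is far from a complete invariant, and these results do not determine the effect of \eqref{eq:map} on cohomology. Group actions might have secondary characteristic classes that their bundles do not see, as flat vector bundles do \cite{Mil}.

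We show that this never happens. Recall that a map is \emph{acyclic} if its homotopy fibres have the integral homology of a point. Equivalently, it induces an isomorphism on homology for every local coefficient system on the target. Let $\Aut_0(A)$ be the path component of the identity.

\begin{thmA}
For every Kirchberg algebra $A$, the map $B\Aut(A)^\delta\to B\Aut(A)$ is acyclic. Thus $\Aut_0(A)$ is a perfect group, and $B\Aut(A)$ is Quillen's plus construction of $B\Aut(A)^\delta$ with respect to this subgroup.
\end{thmA}

The unital case depends on the following result about unitary groups in the norm topology.

\begin{thmB}
For every unital Kirchberg algebra $C$, the map $BU(C)^\delta\to BU(C)$ is acyclic.
\end{thmB}

Neither theorem assumes the UCT. Together with what is known about $B\Aut(A)$, Theorem A has the following consequences.

\begin{corC}
Let $A$ be a Kirchberg algebra and let $D$ be a purely infinite strongly self-absorbing $C^*$-algebra.
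\begin{itemize}
\item[(a)] Let $L$ be an abelian group. Every rule that assigns to each action of each discrete group $\Gamma$ on $A$ a class in $H^n(\Gamma;L)$, naturally in $\Gamma$, comes from a unique class in $H^n(B\Aut(A);L)$. Every $A$-bundle over a CW-complex becomes flat after pulling back along an acyclic map.
\item[(b)] $E^1_D(X)\cong[X,(B\Aut(D\otimes\K)^\delta)^+]$ for every finite CW-complex $X$, and
\[
(B\Aut(\OO_\infty\otimes\K)^\delta)^+\simeq BGL_1(KU).
\]
\item[(c)] The abstract group $\Aut(D)$ is acyclic.
\item[(d)] The Schur multiplier of $\Aut_0(A)$ is $\pi_1(\Aut(A))$. It equals $KK^1(A,A)$ if $A$ is stable, and $\Z/(n-1)$ if $A=\OO_n$ with $n$ finite.
\item[(e)] The lifting obstruction $B\Out(\OO_2)\to K(\T^\delta,3)$ is an acyclic map.
\end{itemize}
\end{corC}

By (b), the groups computed in \cite{DMP} for purely infinite $D$ are determined by the abstract group $\Aut(D\otimes\K)$. Part (d) gives a homological proof of Aiello's recent theorem \cite{Aie} that the abstract group $\Aut(\OO_n)$ determines $n$. Pure infiniteness is essential: the conclusion of Theorem A fails for $D\otimes\K$ whenever $D$ is a stably finite strongly self-absorbing algebra in the UCT class (Proposition~\ref{prop:finite}). We do not compute the homology in that case.

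Theorem A is the analogue of the theorem of Mather and Thurston for homeomorphism groups of compact manifolds \cite{Mat}, \cite{Thu}, \cite{McD}. The closest operator algebraic results that we know concern linear groups. De la Harpe and McDuff \cite{HM} proved that the unitary groups of properly infinite von Neumann algebras are acyclic. Algebraic and topological $K$-theory agree for stable $C^*$-algebras by Suslin and Wodzicki \cite{SW}, who build on work of Higson \cite{Hig}, and for properly infinite ones by Corti\~nas and Phillips \cite{CP}. The proof of excision in \cite{SW} uses affine groups, which have no unitary counterpart. Our proof of Theorem B does not use excision.

The main difficulty in Theorem A is that homology classes are carried by arbitrary actions of non-amenable groups, to which the classification theory does not apply. We overcome it by showing that tensoring with the trivial action on $\OO_\infty$ is injective on homology (Theorem~\ref{thm:stab}). To prove this we enlarge the acting group by unitaries of the central sequence algebra, and let the enlarged group act on $A$ through infinite products. Such products are familiar from the work of Connes \cite{Con}. We also use Meyer's arguments from \cite{Mey}, Mather's infinite repetition trick \cite{Mat}, an orthogonal refinement argument of the kind found in \cite{HM} and \cite{SzW}, and telescoping sums in the spirit of Fack \cite{Fac}.

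Section~2 fixes notation and states the results that we quote. In Section~3 we deduce Theorem A and Corollary C from Theorem B and two further homological statements. Section~4 deals with unitary groups and contains the proofs of Theorem B and of the first of these statements. The second one, Theorem~\ref{thm:stab}, is proved in Section~5.

\section{Classifying spaces, Kirchberg algebras and group actions}

\subsection{Classifying spaces and group homology}
For a topological group $G$, let $G_0$ be the path component of the identity. We take $BG$ to be the classifying space of the simplicial group of singular simplices of $G$. It classifies principal $G$-bundles over CW-complexes. Write $\bB G$ for the homotopy fibre of $BG^\delta\to BG$. It is connected, and $\bB G\simeq\bB G_0$.

Unless other coefficients are shown, homology has coefficients in a fixed but arbitrary field. For a group $S$, the symbol $H_*(S)$ always means the homology of $S$ as a \emph{discrete} group. We often use that inner automorphisms act trivially on it and that it commutes with directed unions.

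\begin{lemma}\label{lem:basic}
\begin{itemize}
\item[(a)] If $H_*(G_0)\to H_*(BG_0)$ is bijective for every field of coefficients, then $\bB G$ is acyclic.
\item[(b)] Let $1\to K\to H\to G\to1$ be a sequence of topological groups that is exact on singular $n$-simplices for every $n$. If $\bB K$ and $\bB G$ are acyclic, so is $\bB H$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The space $BG_0$ is simply connected. If $q>0$ is minimal with $H_q(\bB G_0)\neq0$, the Serre spectral sequence gives an exact sequence
\[
H_{q+1}(G_0)\to H_{q+1}(BG_0)\to H_q(\bB G_0)\to H_q(G_0)\to H_q(BG_0),
\]
which contradicts the hypothesis. A space that is acyclic over every field is acyclic over $\Z$.

(b) The discrete and the topological classifying spaces both form fibre sequences. Hence so do the spaces $\bB K\to\bB H\to\bB G$.
\end{proof}

\begin{lemma}\label{lem:cancel}
Let $\mu\colon S\times S\to S$ be a group homomorphism such that $\mu(\,\cdot\,,1)$ and $\mu(1,\,\cdot\,)$ induce the identity on $H_*(S)$. For homomorphisms $\pi,\rho\colon\Gamma\to S$ put $\pi\boxplus\rho=\mu\circ(\pi,\rho)$. Then $(\pi\boxplus\rho)_*$ depends only on $\pi_*$ and $\rho_*$. If $(\pi\boxplus\rho)_*=(\pi'\boxplus\rho)_*$, then $\pi_*=\pi'_*$.
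\end{lemma}

\begin{proof}
Let $x\in H_n(\Gamma)$ with $n>0$. By the K\"unneth theorem its image under the diagonal is $x\otimes1+1\otimes x+\sum x'\otimes x''$, where $x'$ and $x''$ have degrees less than $n$. So
\[
(\pi\boxplus\rho)_*x=\pi_*x+\rho_*x+\sum\mu_*(\pi_*x'\otimes\rho_*x'').
\]
This proves the first claim. The second follows by induction on $n$.
\end{proof}

Call a group \emph{cubical} if it is the fundamental group of a finite connected locally CAT(0) cube complex. Such a complex is aspherical. Cubical groups are torsion-free, have the Haagerup property \cite{NR} and are exact \cite{CN}. We need Leary's version of the Kan--Thurston theorem.

\begin{theorem}[{\cite{Lea}}]\label{thm:leary}
To every finite simplicial complex $X$ one can attach a finite locally CAT(0) cube complex $TX$ and a map $TX\to X$ inducing an isomorphism on homology. The construction is natural, up to homotopy, for inclusions of subcomplexes.
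\end{theorem}

\subsection{Kirchberg algebras}
We use the following facts. General references are \cite{Ror} and \cite{Gab}.
\begin{itemize}
\item[(K1)] A Kirchberg algebra is unital or stable, has real rank zero, and absorbs $\OO_\infty$. Two stable Kirchberg algebras are isomorphic if they are $KK$-equivalent. The same holds for unital ones if the equivalence preserves the class of the unit.
\item[(K2)] Let $C$ be a unital Kirchberg algebra. Nonzero projections with the same class in $K_0(C)$ are equivalent, and $U(C)/U_0(C)\cong K_1(C)$ \cite{Cun}. The unitaries with finite spectrum are dense in $U_0(C)$ \cite{Phi}. The inclusions $U(C)\to U(M_k(C))$ are weak homotopy equivalences \cite{Zha}.
\item[(K3)] Two injective unital $*$-homomorphisms from a separable unital nuclear $C^*$-algebra to a unital Kirchberg algebra are asymptotically unitarily equivalent if they have the same $KK$-class. In particular this applies to any two unital $*$-homomorphisms defined on $\OO_\infty$.
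\item[(K4)] Two locally trivial bundles with stable Kirchberg fibres over a finite complex $X$ are isomorphic if their section algebras are $KK_X$-equivalent \cite{Kir}, \cite{Gab}. Here $KK_X$ is Kasparov's theory for $C(X)$-algebras.
\end{itemize}
For a stable separable algebra $A$, the unitary group of the multiplier algebra $M(A)$ is connected in norm \cite{CH}, and $K_*(M(A))=0$. In particular, inner automorphisms lie in $\Aut_0(A)$. For strongly self-absorbing $D$, the group $\Aut(D)$ is contractible \cite{DP1}.

\subsection{Group actions}
Let $\alpha$ be an action of $\Gamma$ on $A$. A \emph{cocycle perturbation} of $\alpha$ is an action $g\mapsto\Ad(z_g)\circ\alpha_g$, where the $z_g\in U(M(A))$ satisfy $z_{gh}=z_g\alpha_g(z_h)$. Two actions are \emph{cocycle conjugate} if one is conjugate to a cocycle perturbation of the other. An action is \emph{outer} if $\alpha_g$ is outer for all $g\ne1$. For countable $\Gamma$ we quote the following results.
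\begin{itemize}
\item[(G1)] Two amenable outer actions on stable Kirchberg algebras are cocycle conjugate if they are $KK^\Gamma$-equivalent \cite[Theorem A]{GS}.
\item[(G2)] Every action on a separable nuclear $C^*$-algebra is $KK^\Gamma$-equivalent to an action on a stable Kirchberg algebra \cite{Mey}.
\item[(G3)] If $\Gamma$ is torsion-free and has the Haagerup property, then a $KK^\Gamma$-class between separable algebras is invertible as soon as its image in $KK$ is invertible \cite{HK}, \cite{MN}.
\item[(G4)] If $\Gamma$ is exact, then it has an amenable action on $\OO_\infty$.
\end{itemize}
To see (G4), choose an amenable action on a compact metrizable space. The induced action on the contractible space $Y$ of probability measures is again amenable. Kumjian's Pimsner algebra over $C(Y)$ \cite{Kum}, formed from a faithful covariant representation of infinite multiplicity, is a unital Kirchberg algebra that is unitally $KK$-equivalent to $C(Y)$. So it is isomorphic to $\OO_\infty$. The induced action is amenable, because amenability passes to Pimsner algebras \cite{OS}.

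\section{Flat bundles and the homology of automorphism groups}

\subsection{Flat bundles over cube complexes}
Let $X$ be a finite connected locally CAT(0) cube complex with fundamental group $\Gamma$ and universal cover $\widetilde X$. For a $\Gamma$-algebra $Q$, let $\FF(Q)$ be the flat bundle $\widetilde X\times_\Gamma Q$. We identify bundles with their section algebras. The construction $\FF$ defines a functor from $KK^\Gamma$ to $KK_X$ \cite{Kas}. The next proposition adapts Meyer's treatment of amenable groups \cite{Mey}.

\begin{proposition}\label{prop:flat}
Let $A$ be a stable Kirchberg algebra.
\begin{itemize}
\item[(a)] Two actions of $\Gamma$ on $A$ with isomorphic bundles over $X$ are $KK^\Gamma$-equivalent.
\item[(b)] Every locally trivial $A$-bundle over $X$ is isomorphic to a flat one.
\end{itemize}
\end{proposition}

\begin{proof}
Embed $X$ piecewise linearly in some $\R^{2m}$ and let $W$ be an open regular neighbourhood. We extend bundles from $X$ to $W$ along a deformation retraction. The universal cover $\widetilde W$ is contractible and has a $\Gamma$-invariant framing. Put $P=C_0(\widetilde W)$. By Poincar\'e duality the Dirac class in $KK^\Gamma(P,\C)$ induces an isomorphism on $K$-theory. It is a $KK$-equivalence by the UCT for commutative algebras, and hence a $KK^\Gamma$-equivalence by (G3).

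(a) An isomorphism of the bundles over $W$ lifts to an equivariant isomorphism $P\otimes(A,\alpha)\cong P\otimes(A,\alpha')$. Now use that $P$ is $KK^\Gamma$-equivalent to $\C$.

(b) Let $\EE$ be the given bundle, and let $Q$ be the $\Gamma$-algebra of $C_0$-sections of its pullback to $\widetilde W$. If the action is ignored, then $Q\cong P\otimes A$, which is $KK$-equivalent to $A$. By (G2) and (K1), $Q$ is $KK^\Gamma$-equivalent to an action $\beta$ on $A$.

Consider $Y=(\widetilde X\times\widetilde W)/\Gamma$ with its projections $p_1\colon Y\to X\subset W$ and $p_2\colon Y\to W$. They classify the same principal $\Gamma$-bundle, so they are homotopic and $p_1^*\EE\cong p_2^*\EE$. Regarding $Y$ as a space over $X$ by means of $p_1$, we get isomorphisms of $C(X)$-algebras
\[
\FF(Q)\cong C_0(Y;p_2^*\EE)\cong C_0(Y;p_1^*\EE)\cong\EE\otimes_{C(X)}\FF(P).
\]
Since $\FF(P)$ is $KK_X$-equivalent to $\FF(\C)=C(X)$, the bundles $\FF(A,\beta)$ and $\EE$ are $KK_X$-equivalent. They are isomorphic by (K4).
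\end{proof}

\subsection{Proof of Theorem A for stable algebras}
In this subsection $A$ is a stable Kirchberg algebra and $G=\Aut(A)$. We use two results whose proofs are given in Sections~\ref{sec:mult} and~\ref{sec:stab}, respectively.

\begin{proposition}\label{prop:cocycle}
The discrete group $U(M(A))$ is acyclic. A homomorphism $\Gamma\to G_0$ and any of its cocycle perturbations induce the same map $H_*(\Gamma)\to H_*(G_0)$.
\end{proposition}

\begin{theorem}\label{thm:stab}
The homomorphism $\sigma\colon\Aut_0(A)\to\Aut_0(A\otimes\OO_\infty)$, $\sigma(\alpha)=\alpha\otimes\id$, is injective on homology.
\end{theorem}

The next lemma allows us to make an action amenable at no further homological cost.

\begin{lemma}\label{lem:gamma}
Every cubical group $\Gamma$ has an action $\gamma$ on $\OO_\infty$ with the following property. For each $\alpha\colon\Gamma\to G_0$, the action $\alpha\otimes\gamma$ is amenable and outer, and $(\alpha\otimes\gamma)_*=\sigma_*\alpha_*$.
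\end{lemma}

\begin{proof}
Write $D=\OO_\infty$. We may assume that $\Gamma\ne1$, so that $\Gamma$ is infinite. Let $\gamma_0$ be the tensor product of an action from (G4) with the Bernoulli shift on $D^{\otimes\Gamma}$, transported to $D$. The tensor product of $\gamma_0$ with any action is amenable. It is also outer, because each $g\neq1$ acts nontrivially on central sequences of the Bernoulli factor.

Let $S=\bigcup_k\Aut(D^{\otimes k})\subset\Aut(D^{\otimes\N})$. Interleaving tensor factors gives a homomorphism $\mu\colon S\times S\to S$. On each $\Aut(D^{\otimes k})$, the maps $\mu(\,\cdot\,,1)$ and $\mu(1,\,\cdot\,)$ are conjugate to the inclusion by permutations of finitely many factors. So Lemma~\ref{lem:cancel} applies.

Let $\gamma_1$ be the action $\gamma_0^{\otimes\N}$, transported to $D$. Then $\gamma_0\otimes\gamma_1$ is conjugate to $\gamma_1$, and therefore $\gamma_0\otimes\gamma_1\otimes\id$ and $\id\otimes\gamma_1\otimes\id$ are conjugate in $\Aut(D^{\otimes3})$. This gives $(\gamma_0\boxplus\gamma_1)_*=(1\boxplus\gamma_1)_*$. By cancellation, $\gamma_0\colon\Gamma\to S$ is zero on homology in positive degrees. Let $\gamma$ be the composite $\Gamma\to S\subset\Aut(D^{\otimes\N})\cong\Aut(D)$. Then $\gamma_*$ vanishes in positive degrees, and the K\"unneth theorem gives $(\alpha\otimes\gamma)_*=(\alpha\otimes\id)_*$.
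\end{proof}

\begin{proof}[Proof of Theorem A for stable $A$]
By Lemma~\ref{lem:basic}(a) it suffices to show that $H_n(G_0)\to H_n(BG_0)$ is bijective for $n>0$.

\emph{Surjectivity.} By Theorem~\ref{thm:leary}, any class in $H_n(BG_0)$ is carried by a map $f\colon X\to BG_0$ from a finite connected locally CAT(0) cube complex. Proposition~\ref{prop:flat}(b) gives $\beta\colon\pi_1(X)\to G$ such that $f$ and $B\beta$ are homotopic as maps to $BG$. In particular $\beta$ takes values in $G_0$. As maps to the covering space $BG_0$ of $BG$, they agree up to homotopy and a deck transformation. Deck transformations are induced by conjugation with elements of $G$. After conjugating $\beta$ we thus have $f\simeq B\beta$ in $BG_0$, and the class lies in the image.

\emph{Injectivity.} Let $x\in H_n(G_0)$ map to zero. Then $x$ is the boundary of a class in $H_{n+1}(BG_0,BG_0^\delta)$, which is carried by a pair of finite connected simplicial complexes. Applying Theorem~\ref{thm:leary} to this pair, we obtain:
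\begin{itemize}
\item a homomorphism $i\colon\Gamma\to\Lambda$ of cubical groups;
\item a homomorphism $\alpha\colon\Gamma\to G_0$ and a class $x_0\in H_n(\Gamma)$ with $\alpha_*x_0=x$ and $i_*x_0=0$;
\item a map $B\Lambda\to BG_0$ whose bundle pulls back to $\FF(A,\alpha)$ over $B\Gamma$.
\end{itemize}
As above, the bundle over $B\Lambda$ comes from a homomorphism $\beta\colon\Lambda\to G_0$. The actions $\alpha$ and $\beta i$ have isomorphic bundles, so they are $KK^\Gamma$-equivalent by Proposition~\ref{prop:flat}(a).

Take $\gamma$ from Lemma~\ref{lem:gamma}. By (G1), the actions $\alpha\otimes\gamma$ and $\beta i\otimes\gamma$ are cocycle conjugate. By Proposition~\ref{prop:cocycle}, the maps that they induce on homology differ by an automorphism of $H_n(\Aut_0(A\otimes\OO_\infty))$. Now
\[
(\beta i\otimes\gamma)_*x_0=\sigma_*\beta_*i_*x_0=0,
\]
so $\sigma_*x=(\alpha\otimes\gamma)_*x_0=0$. Theorem~\ref{thm:stab} gives $x=0$.
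\end{proof}

\subsection{Proof of Theorem A for unital algebras}
Let $C$ be a separable unital $C^*$-algebra and $A=C\otimes\K$, with matrix units $e_{ij}\in1\otimes\K$. Let $G'\subset\Aut(A)$ consist of the automorphisms $\alpha$ for which $\alpha(e_{11})$ is equivalent to $e_{11}$. This subgroup is a union of path components. Give $U(M(A))$ the strict topology, and consider the sequence
\begin{equation}\label{eq:seq}
1\longrightarrow U(C)\longrightarrow U(M(A))\rtimes\Aut(C)\longrightarrow G'\longrightarrow1
\end{equation}
with maps $w\mapsto(w^*\otimes1,\Ad\,w)$ and $(u,\beta)\mapsto\Ad(u)\circ(\beta\otimes\id)$.

This sequence is exact on singular simplices. Indeed, if $\Ad(u)\circ(\beta\otimes\id)=\id$, then $u$ commutes with all $e_{ij}$. So $u=w^*\otimes1$ and $\beta=\Ad\,w$ for some $w\in U(C)$. Next, a map $\Delta^n\to G'$ is a $C(\Delta^n)$-linear automorphism $\alpha$ of $C(\Delta^n,A)$. Since $\Delta^n$ is contractible, there is $v\in C(\Delta^n,A)$ with $v^*v=e_{11}$ and $vv^*=\alpha(e_{11})$. The unitary multiplier $u=\sum_i\alpha(e_{i1})ve_{1i}$ satisfies $ue_{ij}u^*=\alpha(e_{ij})$. Hence $\Ad(u^*)\circ\alpha$ has the form $\beta\otimes\id$.

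Now let $C$ be a Kirchberg algebra. The space $\bB U(C)$ is acyclic by Theorem B, and $\bB G'$ is acyclic by the stable case. By Lemma~\ref{lem:basic}(b), $\bB$ of the middle group of \eqref{eq:seq} is acyclic. The space $\bB\Aut(C)$ is a retract of it. In view of (K1), this completes the proof of Theorem A. \qed

\subsection{Consequences, and the stably finite case}

\begin{proof}[Proof of Corollary C]
(a) A natural rule is the same thing as a class in $H^n(B\Aut(A)^\delta;L)$, so the first claim is immediate from Theorem A. For the second, take the homotopy pullback of \eqref{eq:map} along the classifying map of the bundle.

(b) The group $\pi_0(\Aut(D\otimes\K))$ is abelian \cite{DP1}. So $\Aut_0(D\otimes\K)$ is the maximal perfect subgroup, and Theorem A identifies the usual plus construction with $B\Aut(D\otimes\K)$. For $D=\OO_\infty$ this space is $BGL_1(KU)$ by \cite{DP2} and \cite[Section~5]{DMP}.

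(c) This holds because $\Aut(D)$ is contractible.

(d) By Theorem A and the Hurewicz theorem,
\[
H_2(\Aut_0(A);\Z)\cong H_2(B\Aut_0(A);\Z)\cong\pi_1(\Aut(A)).
\]
The stated values are computed in \cite{Dad}, where it is also shown that $\Aut(\OO_n)$ is path connected.

(e) Let $A=\OO_2\otimes\K$. By \eqref{eq:seq} we have $\Out(A)=\Out(\OO_2)$. The space $\Aut(A)$ is weakly contractible \cite{DP1}, so $\Aut(A)^\delta$ is acyclic. Let $Y$ be the classifying space of the discrete crossed module $U(M(A))\to\Aut(A)$. The map $B\Aut(A)^\delta\to Y$ has homotopy fibre $BU(M(A))^\delta$, so $Y$ is acyclic by Proposition~\ref{prop:cocycle}. The only nontrivial homotopy groups of $Y$ are $\pi_1=\Out(A)$ and $\pi_2=\T$, with trivial action. Thus $Y$ is the homotopy fibre of its $k$-invariant, which is the lifting obstruction.
\end{proof}

\begin{proposition}\label{prop:finite}
Let $D$ be a stably finite strongly self-absorbing $C^*$-algebra in the UCT class, and let $G=\Aut(D\otimes\K)$. Then $H_2(BG_0;\Z)=0$, while $H_2(G_0;\Z)$ surjects onto $\R/K_0(D)$.
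\end{proposition}

\begin{proof}
The first claim holds since $\pi_1(G)=K_1(D)=0$ \cite{DP1}. For $C=D$ the middle group of \eqref{eq:seq} is path connected, so $G'=G_0$. It acts on the normal subgroup $U(D)$ through $\Aut(D)$.

The group $U(D)$ is connected and $D$ has a unique tracial state. Hence the determinant $U(D)\to\R/K_0(D)$ of \cite{HS} is $\Aut(D)$-invariant. Pushing out \eqref{eq:seq} gives a central extension of $G_0$ by $\R/K_0(D)$, and so a homomorphism $H_2(G_0;\Z)\to\R/K_0(D)$. For $\theta\in\R$, choose unitaries $u,v\in M(\K)$ with $uvu^*v^*=e^{2\pi i\theta}$. Then $\Ad\,u$ and $\Ad\,v$ commute, and the resulting class in $H_2(G_0;\Z)$ is sent to $\pm\theta$.
\end{proof}

\section{The homology of unitary groups}

\subsection{Passing to corners}
In this subsection $C$ is either a unital Kirchberg algebra or the multiplier algebra of a stable Kirchberg algebra $A$. Call a projection in $C$ \emph{large} if it is nonzero in the first case, and if it does not lie in $A$ in the second. In the second case, a large projection $p$ gives a non-unital, hence stable, algebra $pAp$. So $p\sim1$ by Brown's theorem \cite{Bro}. In both cases a corner cut out by a large projection is an algebra of the same kind as $C$, and we have:
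\begin{itemize}
\item[(L1)] a large projection dominates two orthogonal projections equivalent to $1$;
\item[(L2)] large projections with the same class in $K_0(C)$ are equivalent;
\item[(L3)] for large $p$, the map $U(pCp)/U_0(pCp)\to K_1(C)$ is bijective.
\end{itemize}

\begin{lemma}\label{lem:refine}
Any two large projections $p,q$ have large subprojections $p'\le p$ and $q'\le q$ with $p'q'=0$.
\end{lemma}

\begin{proof}
In the first case put $A=C$. We begin with an observation.
\begin{itemize}
\item[$(*)$] If $e\in A$ is a nonzero projection and $q\in C$ is a projection, then there are projections $e',f\in A$ with $0\neq e'\le e$, $f\le q$ and $e'(q-f)=0$.
\end{itemize}
If $eq=0$, take $e'=e$ and $f=0$. Otherwise choose $0<\varepsilon<\|eqe\|$ and a nonzero projection $e'$ in the hereditary subalgebra generated by $(eqe-\varepsilon)_+$. Then $e'qe'\ge\varepsilon e'$. The range projection $f=qe'(e'qe')^{-1}e'q$ of $qe'$ has the required property.

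In the first case, apply $(*)$ with $e=p$. If $f\neq0$, then replacing $e'$ by a proper nonzero subprojection makes $f$ strictly smaller. So we can arrange that $f\ne q$, and we take $p'=e'$ and $q'=q-f$.

In the second case, fix a strictly positive $h\in A$ and put $p_0=p$, $q_0=q$. Suppose that large projections $p_n,q_n$ are given. Since $p_nAp_n$ is stable, it contains a nonzero projection $e$ with $\|eh\|<2^{-n}$. By $(*)$ there are $0\ne e_n\le e$ and $f_n\le q_n$ in $A$ with $e_n\perp q_n-f_n$. In the same way we find projections $0\ne d_n\le q_n-f_n$ and $g_n\le p_n-e_n$ in $A$ such that
\[
\|d_nh\|<2^{-n},\qquad d_n\perp p_n-e_n-g_n.
\]
Put $p_{n+1}=p_n-e_n-g_n$ and $q_{n+1}=q_n-f_n-d_n$. These are again large. The projections $e_0,d_0,e_1,d_1,\dots$ are mutually orthogonal. The sums $p'=\sum e_n$ and $q'=\sum d_n$ converge strictly and do not lie in $A$.
\end{proof}

For a large projection $r$, write $U_0(r)=U_0(rCr)$ and embed this group in $U_0(C)$ by $u\mapsto u+1-r$.

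\begin{proposition}\label{prop:corner}
For every large projection $r$, the map $H_*(U_0(r))\to H_*(U_0(C))$ is bijective.
\end{proposition}

\begin{proof}
Let $\VV$ be the set of partial isometries $v\in C$ such that $v^*v$, $1-v^*v$ and $1-vv^*$ are large. Order it by setting $v\le w$ if $v=wv^*v$. Let $\PP\subset\VV$ be the subset of projections.

We claim that the nerves of $\VV$ and $\PP$ are contractible. Let $\VV_0\subset\VV$ be finite and nonempty. Apply Lemma~\ref{lem:refine} repeatedly, first to source projections and then to range projections. This gives elements $v'\le v$ of $\VV$, for $v\in\VV_0$, with mutually orthogonal sources and mutually orthogonal ranges. After shrinking one of them by (L1), their sum $w$ lies in $\VV$. The map
\[
f\colon\VV_0\to\VV,\qquad f(v)=\sum_{y\in\VV_0,\ y\le v}y',
\]
preserves the order and satisfies $v\ge f(v)\le w$. So the inclusion of $\VV_0$ is null-homotopic. If $\VV_0\subset\PP$, the whole construction takes place in $\PP$. This proves the claim.

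The group $U_0(C)$ acts on $\VV$ by left multiplication. By (L2) and (L3), every $v\in\VV$ has the form $uv^*v$ with $u\in U_0(C)$. Hence each orbit of chains in $\VV$ contains exactly one chain $p_0<\dots<p_i$ in $\PP$. By (L3), the stabiliser of that chain is $U_0(1-p_i)$. We obtain a spectral sequence
\[
E^1_{ij}=\bigoplus_{p_0<\dots<p_i}H_j(U_0(1-p_i))\ \Longrightarrow\ H_{i+j}(U_0(C)),
\]
in which $d^1$ is the alternating sum of the maps induced by inclusions.

Assume that the proposition holds in degrees $j<n$, for all $C$ and $r$. For such $j$, the $j$-th row is the chain complex of $\PP$ with constant coefficients $H_j(U_0(C))$. So $E^2_{ij}=0$ for $i>0$ and $j<n$. It follows that $H_n(U_0(C))$ is spanned by the images of the groups $H_n(U_0(1-p))$ with $p\in\PP$. By (L1), there is an element of $\VV$ with source $1-p$ and range below $r$. It extends to a unitary in $U_0(C)$, which conjugates $U_0(1-p)$ into $U_0(r)$. This proves surjectivity in degree $n$.

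For injectivity, choose $r_0\le r$ with $r_0$ and $r-r_0$ large. By surjectivity for $rCr$, every class in $H_n(U_0(r))$ comes from $U_0(r_0)$. By (L1), there is an isometry $s\in C$ with $sr_0=r_0$ and $ss^*\le r$. The homomorphism
\[
U_0(C)\to U_0(r),\qquad u\mapsto sus^*+r-ss^*,
\]
restricts to the inclusion on $U_0(r_0)$. So a class in $H_n(U_0(r))$ that vanishes in $H_n(U_0(C))$ is zero.
\end{proof}

\subsection{Proof of Proposition \ref{prop:cocycle}}\label{sec:mult}
Put $\UU=U(M(A))=U_0(M(A))$. Choose isometries $s_1,s_2\in M(\K)\subset M(A)$ such that $s_1s_1^*+s_2s_2^*=1$ and such that the range projections of $y_n=s_2^ns_1$, $n\ge0$, have strict sum $1$. Define
\[
\mu(u,v)=s_1us_1^*+s_2vs_2^*,\qquad\rho(u)=\sum_ny_nuy_n^*.
\]
The endomorphisms $\mu(\,\cdot\,,1)$ and $\mu(1,\,\cdot\,)$ of $\UU$ are bijective on homology by Proposition~\ref{prop:corner}. Each of them is conjugate to its own square, since $s_i^2\in\UU s_i$ by (L2). So both induce the identity, and Lemma~\ref{lem:cancel} applies. We have $\id\boxplus\rho=\rho$, and therefore $(\id\boxplus\rho)_*=(1\boxplus\rho)_*$. By cancellation, the identity of $\UU$ and the trivial homomorphism induce the same map on homology. This holds over every field, so $\UU$ is acyclic.

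Now let $\alpha\colon\Gamma\to G_0$ be a homomorphism and let $z$ be a cocycle for it. Since $\UU$ is acyclic, the projection $\UU\rtimes_\alpha\Gamma\to\Gamma$ is bijective on homology. Its two sections $g\mapsto(1,g)$ and $g\mapsto(z_g,g)$ therefore induce the same map. Composing with the homomorphism $(u,g)\mapsto\Ad(u)\circ\alpha_g$ gives the second claim. \qed

\subsection{Homotopy invariance and proof of Theorem B}
Let $C$ be any unital $C^*$-algebra and put $U^0_\infty(C)=\bigcup_kU_0(M_k(C))$. By a \emph{representation} of a group $\Gamma$ over $C$ we mean a homomorphism $\pi\colon\Gamma\to U(pM_k(C)p)$, with $p$ a projection, all of whose values have trivial class in $K_1(C)$. Adding $1-p$ gives a homomorphism $\Gamma\to U^0_\infty(C)$. Let $[\pi]$ denote the induced map on homology.

A partial isometry $v$ with $v^*v=p$ extends to a unitary in $U^0_\infty(C)$, so $[v\pi v^*]=[\pi]$. Lemma~\ref{lem:cancel} applies to the interleaving block sum on $U^0_\infty(C)$. Thus the maps $[\pi]$ form a commutative monoid with cancellation under the operation $[\pi]+[\rho]=[\pi\oplus\rho]$.

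\begin{lemma}\label{lem:asymp}
Let $\pi,\pi'\colon\Gamma\to U(C)$ be representations. Suppose that $\pi'$ commutes with two isometries $s_1,s_2\in C$ with orthogonal ranges. Suppose also that there is a continuous path $(u_t)_{t\ge0}$ in $U(C)$ with $u_t\pi(g)u_t^*\to\pi'(g)$ for all $g$. Then $[\pi]=[\pi']$.
\end{lemma}

\begin{proof}
Choose $t_n\to\infty$ such that $v_n=u_{t_{n+1}}u_{t_n}^*$ tends to $1$, and put $\pi_n=\Ad(u_{t_n})\circ\pi$. The isometries $y_n=s_1^ns_2$, $n\ge0$, have orthogonal ranges and commute with $\pi'$. Define
\begin{gather*}
\Pi=\pi'+\sum_ny_n(\pi_n-\pi')y_n^*,\qquad
\Pi'=\pi'+\sum_ny_n(\pi_{n+1}-\pi')y_n^*,\\
V=1+\sum_ny_n(v_n-1)y_n^*.
\end{gather*}
For each $g\in\Gamma$ the series converge in norm, since their terms are orthogonal and tend to zero. By inspecting partial sums we see that $\Pi$ and $\Pi'$ are representations, that $V$ is unitary, and that $V\Pi V^*=\Pi'$. With $r=1-s_1s_1^*-s_2s_2^*$ we have
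\[
\Pi=s_1\Pi's_1^*+s_2\pi_0s_2^*+r\pi',\qquad\pi'=s_1\pi's_1^*+s_2\pi's_2^*+r\pi'.
\]
The second identity shows that $r\pi'$ is a representation. Hence
\[
[\Pi]=[\Pi]+[\pi]+[r\pi'],\qquad[\pi']=[\pi']+[\pi']+[r\pi'].
\]
Cancellation gives $[\pi]+[r\pi']=0=[\pi']+[r\pi']$, and so $[\pi]=[\pi']$.
\end{proof}

\begin{proposition}\label{prop:homotopy}
Suppose that $C\cong C\otimes\OO_\infty$. Let $\pi\colon\Gamma\to U_0(C\otimes C([0,1]))$ be a homomorphism with endpoint evaluations $\pi_0$ and $\pi_1$. Then $[\pi_0]=[\pi_1]$.
\end{proposition}

\begin{proof}
Write $D=\OO_\infty$. By (K3), every unital endomorphism of $D$ is asymptotically inner. Since $C\cong C\otimes D$, there is therefore an isomorphism $\theta\colon C\otimes D\otimes D\to C$ such that $c\mapsto\theta(c\otimes1\otimes1)$ is asymptotically inner. The representation $\theta\circ(\pi_i\otimes1\otimes1)$ commutes with a unital copy of $D$, so its class is $[\pi_i]$ by Lemma~\ref{lem:asymp}. It thus suffices to show that $[\pi_0\otimes1\otimes1]=[\pi_1\otimes1\otimes1]$ over $C\otimes D\otimes D$.

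Choose a unital embedding $j\colon C([0,1])\to D$ and put $\rho=(\id\otimes j)\circ\pi$. The unital embeddings $j\oplus\mathrm{ev}_0$ and $j\oplus\mathrm{ev}_1$ of $C([0,1])$ in $M_2(D)$ are homotopic. By (K3) they are asymptotically unitarily equivalent. The same then holds for the representations $\rho\oplus(\pi_0\otimes1)$ and $\rho\oplus(\pi_1\otimes1)$ in $M_2(C\otimes D)$. After tensoring with a further copy of $1_D$, Lemma~\ref{lem:asymp} gives
\[
[\rho\otimes1]+[\pi_0\otimes1\otimes1]=[\rho\otimes1]+[\pi_1\otimes1\otimes1].
\]
Now cancel $[\rho\otimes1]$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $C$ be a unital Kirchberg algebra and put $C_n=C(\Delta^n,C)$. The identity of $C_n$ is homotopic to evaluation at a vertex followed by the inclusion of constant functions. Apply Proposition~\ref{prop:homotopy} to this homotopy, for the algebra $M_k(C_n)$ and the group $\Gamma=U_0(M_k(C_n))$, and let $k\to\infty$. It follows that $U^0_\infty(C)\to U^0_\infty(C_n)$ is bijective on homology for every $n$.

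The group of singular $n$-simplices of $U_0(M_k(C))$ is $U_0(M_k(C_n))$. The spectral sequence of a simplicial space therefore shows that
\[
\varinjlim_kH_*(U_0(M_k(C)))\longrightarrow\varinjlim_kH_*(BU_0(M_k(C)))
\]
is bijective. The connecting maps are isomorphisms, on the left by Proposition~\ref{prop:corner} and on the right by (K2). So $H_*(U_0(C))\to H_*(BU_0(C))$ is bijective, and Lemma~\ref{lem:basic}(a) applies.
\end{proof}

\section{Homological stability under tensoring with $\OO_\infty$}\label{sec:stab}

This section contains the proof of Theorem~\ref{thm:stab}. Throughout, $A$ is a stable Kirchberg algebra, $G=\Aut(A)$ and $D=\OO_\infty$.

\subsection{Central sequences}
Let $F$ be the algebra of bounded sequences $(x_k)$ in $M(A)$ with $\|[x_k,a]\|\to0$ for all $a\in A$, modulo the sequences that tend to zero strictly. Multiplication by an approximate unit identifies $F$ with Kirchberg's central sequence algebra $F_\infty(A)$. Every such sequence satisfies $[x_k,m]\to0$ strictly for each $m\in M(A)$. The group $G$ acts on $F$, and inner automorphisms act trivially. We use Szab\'o's equivariant McDuff theorem in the following form.

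\begin{theorem}[{\cite{Sza}}]\label{thm:mcduff}
Let $\beta$ be an action of a countable group on $A$. If there is a unital $*$-homomorphism from $D$ to the fixed point algebra $F^\beta$, then $\beta$ is cocycle conjugate to $\beta\otimes\id_D$.
\end{theorem}

Put $N=U_0(F)$. It is generated by the unitaries $e^{ih}$ with $h=h^*\in F$.

\begin{lemma}\label{lem:copies}
Let $S\subset F$ be a separable self-adjoint subset. There is a unital $*$-homomorphism $D\to F\cap S'$, and any two are conjugate by a unitary in $N\cap S'$.
\end{lemma}

\begin{proof}
Write $A\cong A\otimes D^{\otimes\N}$, and let $\psi_l\colon D\to M(A)$ be the inclusion of the $l$-th copy of $D$. For $d\in D$ and $m\in M(A)$, we have $[\psi_l(d),m]\to0$ strictly. Choose representing sequences for a countable dense subset of $S$. If $l(k)$ grows fast enough, then $(\psi_{l(k)})_k$ defines a unital $*$-homomorphism $D\to F\cap S'$.

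Given $\varphi,\psi\colon D\to F\cap S'$, use the first part to find $\chi\colon D\to F\cap S'$ commuting with both. It suffices to conjugate $\varphi$ to $\chi$. The two maps combine to a $*$-homomorphism $D\otimes D\to F\cap S'$. By (K2) and (K3), there are self-adjoint $h_j\in D\otimes D$ with $\|h_j\|\le\pi$ and
\[
e^{ih_j}(d\otimes1)e^{-ih_j}\to1\otimes d\qquad(d\in D).
\]
Represent their images in $F$ by self-adjoint sequences $(h_{j,k})_k$ of norm at most $\pi$. For a bounded self-adjoint sequence, the requirements that it define an element $h\in F\cap S'$ and that $\Ad(e^{ih})\circ\varphi=\chi$ amount to countably many limit conditions. The sequences $(h_{j,k})_k$ satisfy each condition up to an error that tends to zero as $j\to\infty$. Hence $(h_{j(k),k})_k$ satisfies all of them if $j(k)\to\infty$ slowly enough.
\end{proof}

Fix a unital $*$-homomorphism $\varphi\colon D\to F$ and put $N_\varphi=N\cap\varphi(D)'$.

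\begin{lemma}\label{lem:N}
The inclusion $N_\varphi\to N$ is bijective on homology.
\end{lemma}

\begin{proof}
Let $N_0\subset N_1$ be countable subgroups of $N$ with $N_0\subset N_\varphi$. Choose $\psi\colon D\to F\cap N_1'$. Both $\varphi$ and $\psi$ commute with $N_0$, so $\psi=\Ad(w)\circ\varphi$ for some $w\in N\cap N_0'$. Then $\Ad(w^*)$ maps $N_1$ into $N_\varphi$ and fixes $N_0$ pointwise.

Taking $N_0=1$, we see that every countable subgroup of $N$ is conjugate to a subgroup of $N_\varphi$. This gives surjectivity. A class in the kernel is carried by some $N_0$ and dies in some $N_1\supset N_0$. Applying $\Ad(w^*)$ shows that it already dies in $N_\varphi$.
\end{proof}

\subsection{Infinite products of central unitaries}
Let $\Gamma\subset G_0$ be a countable subgroup and let $\alpha$ denote its action. The semidirect product $\widehat\Gamma=N\rtimes\Gamma$ acts on $F$ by $(c,g)\cdot x=c\,\alpha_g(x)c^*$. Let $\widehat\Gamma_\varphi$ be the subgroup that fixes $\varphi(D)$ pointwise. We now make countable subgroups of $\widehat\Gamma$ act on $A$ itself.

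\begin{proposition}\label{prop:product}
Let $\Lambda\subset\widehat\Gamma$ be a countable subgroup containing $\Gamma$, and put $\Lambda_\varphi=\Lambda\cap\widehat\Gamma_\varphi$. There is a homomorphism $\beta\colon\Lambda\to G_0$ such that
\begin{itemize}
\item[(a)] $\beta|_\Gamma$ is a cocycle perturbation of $\alpha$;
\item[(b)] $\beta|_{\Lambda_\varphi}$ is cocycle conjugate to $\beta|_{\Lambda_\varphi}\otimes\id_D$.
\end{itemize}
\end{proposition}

\begin{proof}
For $\lambda=(c,g)\in\Lambda$, write $c_\lambda=c$ and $\alpha_\lambda=\alpha_g$. Then $c_{\lambda\mu}=c_\lambda\alpha_\lambda(c_\mu)$ in $F$. Write $c_\lambda$ as a product of exponentials and lift the exponents. This gives paths $c^k_\lambda(t)$, $t\in[0,1]$, in $U(M(A))$ such that:
\begin{itemize}
\item $c^k_\lambda(0)=1$, and the endpoints $c^k_\lambda=c^k_\lambda(1)$ represent $c_\lambda$;
\item $\Ad(c^k_\lambda(t))\to\id$ in $G$ as $k\to\infty$, uniformly in $t$.
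\end{itemize}
For $\lambda\in\Gamma$ we take the constant paths. Let $(d_i)$ be dense in the unit ball of $D$, and let $(x_i^k)_k$ be a sequence of contractions representing $\varphi(d_i)$. Fix complete metrics for the Polish groups $G$ and $U(M(A))$, the latter with the strict topology. For a strictly positive $h\in A$, the norm $|x|=\|xh\|+\|hx\|$ induces the strict topology on bounded subsets of $M(A)$.

\emph{Step 1: an inductive construction.} We choose $k_1<k_2<\cdots$ and put
\[
v^0_\lambda=1,\qquad v^n_\lambda=v^{n-1}_\lambda c_\lambda^{k_n},\qquad
\beta^n_\lambda=\Ad(v^n_\lambda)\circ\alpha_\lambda,\qquad
w^n_{\lambda,\mu}=v^n_\lambda\,\alpha_\lambda(v^n_\mu)\,(v^n_{\lambda\mu})^*.
\]
Enumerate $\Lambda$. We require the following for all $\lambda,\mu$ among its first $n$ elements and all $i\le n$:
\begin{itemize}
\item[(i)] the path $t\mapsto\Ad(v^{n-1}_\lambda c^{k_n}_\lambda(t))\circ\alpha_\lambda$ stays within $2^{-n}$ of $\beta^{n-1}_\lambda$;
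\item[(ii)] $w^n_{\lambda,\mu}$ is within $2^{-n}$ of $w^{n-1}_{\lambda,\mu}$;
\item[(iii)] $|\beta^n_\lambda(x_i^{k_j})-\beta^{n-1}_\lambda(x_i^{k_j})|<2^{-n}$ for all $j<n$;
\item[(iv)] $|\beta^n_\lambda(x_i^{k_n})-x_i^{k_n}|<2^{-n}$ if $\lambda\in\Lambda_\varphi$.
\end{itemize}
Given $k_1,\dots,k_{n-1}$, these finitely many conditions hold for all large $k=k_n$. For (i) and (iii), this follows from $\Ad(c^k_\lambda(t))\to\id$. For (ii), write
\[
w^n_{\lambda,\mu}=v^{n-1}_\lambda\cdot\big(c^k_\lambda\,\alpha_\lambda(v^{n-1}_\mu)\,(c^k_\lambda)^*\big)\cdot\big(c^k_\lambda\,\alpha_\lambda(c^k_\mu)\,(c^k_{\lambda\mu})^*\big)\cdot(v^{n-1}_{\lambda\mu})^*.
\]
As $k\to\infty$, the two bracketed factors converge strictly to $\alpha_\lambda(v^{n-1}_\mu)$ and to $1$. For (iv), note that the sequence $\big(c^k_\lambda\alpha_\lambda(x_i^k)(c^k_\lambda)^*\big)_k$ represents $\lambda\cdot\varphi(d_i)=\varphi(d_i)$, and that $\Ad(v^{n-1}_\lambda)$ acts trivially on $F$.

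\emph{Step 2: the limit.} By (i) and (ii), the limits $\beta'_\lambda=\lim_n\beta^n_\lambda$ and $w_{\lambda,\mu}=\lim_nw^n_{\lambda,\mu}$ exist. The paths in (i) concatenate to a path from $\alpha_\lambda$ to $\beta'_\lambda$, so $\beta'_\lambda\in G_0$. The identities
\begin{equation}\label{eq:twisted}
\beta'_\lambda\beta'_\mu=\Ad(w_{\lambda,\mu})\circ\beta'_{\lambda\mu},\qquad
\beta'_\lambda(w_{\mu,\nu})\,w_{\lambda,\mu\nu}=w_{\lambda,\mu}\,w_{\lambda\mu,\nu}
\end{equation}
hold because they hold for each pair $(\beta^n,w^n)$. On $\Gamma$ we have $\beta'=\alpha$ and $w=1$. For fixed $i$ and $\lambda\in\Lambda_\varphi$, conditions (iii) and (iv) give
\[
|\beta'_\lambda(x_i^{k_n})-x_i^{k_n}|\le2^{1-n}\qquad\text{for all large }n.
\]
Passing to the subsequence $(k_n)$ is a unital endomorphism of $F$. Its composite with $\varphi$ is thus a unital $*$-homomorphism $D\to F$ whose image is fixed by $\beta'_\lambda$ for every $\lambda\in\Lambda_\varphi$.

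\emph{Step 3: removing the twist.} We use the trick of Packer and Raeburn \cite{PR}. Since $A$ is stable, there are isometries $V_\nu\in M(A)$, $\nu\in\Lambda$, whose range projections have strict sum $1$. Define unitaries
\[
z_\lambda=\sum_{\nu\in\Lambda}V_{\lambda\nu}\,w_{\lambda,\nu}^*\,\beta'_\lambda(V_\nu)^*.
\]
By \eqref{eq:twisted},
\[
z_\lambda\beta'_\lambda(z_\mu)w_{\lambda,\mu}
=\sum_\nu V_{\lambda\mu\nu}\,w_{\lambda,\mu\nu}^*\,\beta'_\lambda(w_{\mu,\nu})^*\,w_{\lambda,\mu}\,\beta'_{\lambda\mu}(V_\nu)^*=z_{\lambda\mu}.
\]
Hence $\beta_\lambda=\Ad(z_\lambda)\circ\beta'_\lambda$ defines a homomorphism $\Lambda\to G_0$. The restriction of $z$ to $\Gamma$ is a cocycle for $\alpha$, which proves (a). The automorphisms $\beta_\lambda$ and $\beta'_\lambda$ act in the same way on $F$, so (b) follows from Step 2 and Theorem~\ref{thm:mcduff}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:stab}}
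Let $x\in H_n(G_0)$ satisfy $\sigma_*x=0$. Choose a countable subgroup $\Gamma\subset G_0$ and a class $x_0\in H_n(\Gamma)$ that maps to $x$.

By Lemma~\ref{lem:copies}, $N$ acts transitively on the unital $*$-homomorphisms $D\to F$. So $\widehat\Gamma_\varphi$ surjects onto $\Gamma$, with kernel $N_\varphi$. Compare the Hochschild--Serre spectral sequences of the extensions
\[
1\to N_\varphi\to\widehat\Gamma_\varphi\to\Gamma\to1\qquad\text{and}\qquad1\to N\to\widehat\Gamma\to\Gamma\to1.
\]
By Lemma~\ref{lem:N}, the inclusion $\widehat\Gamma_\varphi\to\widehat\Gamma$ is bijective on homology. In particular, the image of $x_0$ in $H_n(\widehat\Gamma)$ comes from $\widehat\Gamma_\varphi$. Since homology commutes with directed unions, there are a countable subgroup $\Lambda$ with $\Gamma\subset\Lambda\subset\widehat\Gamma$ and a class $y\in H_n(\Lambda_\varphi)$ such that $x_0$ and $y$ have the same image in $H_n(\Lambda)$.

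Let $\beta$ be as in Proposition~\ref{prop:product}. By part (a) and Proposition~\ref{prop:cocycle},
\[
x=(\beta|_\Gamma)_*x_0=(\beta|_{\Lambda_\varphi})_*y.
\]
By part (b) and Proposition~\ref{prop:cocycle}, there is an isomorphism $\theta\colon A\to A\otimes D$ such that the induced isomorphism $\theta_*\colon H_n(G_0)\to H_n(\Aut_0(A\otimes D))$ satisfies
\[
\theta_*x=(\beta|_{\Lambda_\varphi}\otimes\id_D)_*y=\sigma_*x=0.
\]
Therefore $x=0$. \qed

\end{document}
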